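\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{{S^1}}
\newcommand{\Dc}{\bar{D}^2}
\newcommand{\Do}{D^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ha}{\mathcal{H}^1}

\title{The approximation problem for saddle discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that every continuous saddle disc in $\R^n$ is a uniform limit of polyhedral and of smooth saddle discs. The smooth discs can be chosen immersed if $n\geq 4$, but in general not if $n=3$. Saddle graphs over a round disc are limits of smooth saddle graphs in every codimension. The proof enlarges the target and projects back, as Creutz did to solve Plateau's problem for singular curves.
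\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main result}
Every convex surface is a limit of convex polyhedra and of smooth convex surfaces. Is the same true for saddle surfaces?

A continuous map $s:\Dc\to\R^n$ is a \textit{saddle disc} if no hyperplane cuts a cap off it. That is, for every affine function $A$ each component of $\{A\circ s>0\}$ meets the boundary circle $\K$. For smooth immersions into $\R^3$ this means that the Gauss curvature is nonpositive. Saddle surfaces without any regularity were studied by Shefel in the 1960s, see \cite{She64}, \cite{She65} and the accounts in \cite{BS92} and \cite[chapter~4]{AKP19}. The saddle condition is closed under uniform limits. It is however not preserved by sums, so neither mollification nor interpolation produces saddle approximations. Results on smooth saddle surfaces have accordingly been extended to singular ones by separate arguments, as in \cite{She64}, \cite{Kal02}, \cite{BI13} and \cite{PS19b}. To our knowledge polyhedral approximation goes back to Shefel for $n=2$, while for $n\geq 3$ the question has remained open, even for graphs. We answer it as follows.

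\begin{Thm}\label{thm1}
Let $s:\Dc\to\R^n$ be a saddle disc.
\begin{enumerate}
\item $s$ is a uniform limit of polyhedral saddle discs.
\item $s$ is a uniform limit of smooth saddle discs. These may be chosen to be immersions if $n\geq 4$, and immersions outside finite sets if $n=3$.
\end{enumerate}
\end{Thm}

Here a \textit{triangulation} is a homeomorphism of $\Dc$ with a finite simplicial complex, and a map is \textit{polyhedral} if it is affine on the triangles of some triangulation. Nothing is assumed about $s$ beyond the definition. In particular it may collapse continua and its boundary curve may have infinite length.

The singular points for $n=3$ cannot be avoided.

\begin{Thm}\label{thm2}
The saddle disc $s(z)=(z^2,\operatorname{Re}e^z)$ in $\mathbb{C}\times\R=\R^3$ is not a uniform limit of smooth immersed saddle discs.
\end{Thm}

This disc has self-intersections. We do not decide whether there is an embedded example.

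\subsection{Sketch of proof}
To solve Plateau's problem for a singular curve $\gamma$, Creutz \cite{Cre19} attaches a collar to $\R^n$ along $\gamma$. The free rim of the collar is a chord-arc Jordan curve. This forces the minimal disc spanning it to be regular, and a retraction onto $\R^n$ gives the solution.

We borrow the idea of enlarging the target and projecting back. As the saddle condition is affine, we work in $\R^2\times\R^n$, with the curve $\Gamma(b)=(b,\gamma(b))$ and a linear projection. Lytchak and Stadler use such product curves for least area discs in \cite{LS26}. We take $\gamma$ smooth and close to $s_{|\K}$, and lift $s$ to almost saddle discs spanning $\Gamma$. The shape of $\Gamma$ forces these to converge, after reparametrization, to a Lipschitz saddle graph whose projection is close to $s$. This is done in section~\ref{sec4}.

Lipschitz saddle graphs $G$ are treated in section~\ref{sec3}. On a fine triangulation we look for a map $y$ such that, at each interior vertex $v$, the point $y(v)$ is the point nearest to $G(v)$ in the convex hull of the neighbouring values of $y$. In the limit $y$ has lengths no greater than those of $G$, and $G-y$ is normal to $y$. The first property alone does not imply $y=G$, see \cite[section~10]{PS19a} and \cite{Koh26}. We show that the two together do.

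Theorem~\ref{thm2} is proved in section~\ref{sec5}. The point is that saddle surfaces cannot wrinkle near a smooth surface that contains no straight segments.

\subsection{Non-parametric version}
For graphs no singular points are needed. In fact the saddle condition characterizes the limits of solutions of linear elliptic equations.

\begin{Thm}\label{thm3}
Let $u:\Dc\to\R^n$ be continuous. Then $z\mapsto(z,u(z))$ is a saddle disc if and only if $u$ is a uniform limit of smooth maps $u_k:\Dc\to\R^n$ satisfying
\[
\sum_{i,j=1}^2 a_k^{ij}\,\partial_i\partial_j u_k=0
\]
for some smooth fields $(a_k^{ij})$ of positive definite symmetric matrices.
\end{Thm}

In particular every continuous saddle function on $\Dc$ is a uniform limit of smooth functions with $\det D^2u_k\leq 0$.

\section{Reminder: Saddle maps}
A \textit{cap} of a continuous function $a:\Dc\to\R$ is a component of $\{a>0\}$ that misses $\K$. Components of $\{a>0\}$ are relatively open and path connected, and $a$ vanishes on their relative boundary. So $s$ is saddle if and only if
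\begin{equation}\label{max}
\max_{\bar V}\ \ell\cdot s=\max_{\partial V}\ \ell\cdot s
\end{equation}
for all $\ell\in\R^n$ and all nonempty open $V\subset\Do$. Affine images, reparametrizations and restrictions to subdiscs of saddle discs are therefore saddle.

We call a continuous map $u:\Dc\to\R^n$ \textit{$\delta$-saddle} if for every unit vector $\ell$ and every $z\in\Dc$ there is a path from $z$ to $\K$ along which $\ell\cdot u>\ell\cdot u(z)-\delta$. Such a map satisfies \eqref{max} up to an error $\delta|\ell|$. Hence a uniform limit of $\delta_k$-saddle maps with $\delta_k\to0$ is saddle.

A polyhedral map $y$ is a \textit{convex combination map} if at each interior vertex $v$
\[
y(v)=\sum_{u\sim v}w_{vu}\,y(u),\qquad w_{vu}>0,\quad \sum_{u\sim v}w_{vu}=1,
\]
where $u$ runs over the neighbours of $v$, compare \cite{Tut63} and \cite{Flo03}. Such a map is saddle. Indeed, on a component of $\{A\circ y>0\}$ the maximum is attained at a vertex, and it propagates from interior vertices to all their neighbours.

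For a smooth curve $\gamma:\K\to\R^n$ we fix $\kappa=\kappa(\gamma)\in(0,1]$ such that $\kappa|\gamma'|\leq\frac12$ and $\kappa|\gamma''|\leq\frac12$. For $e\in\K$ and $|\zeta|\leq\kappa$ consider the function
\begin{equation}\label{uni}
\K\to\R,\qquad b\mapsto e\cdot b+\zeta\cdot\gamma(b).
\end{equation}
Its derivative can vanish only within angle $\frac\pi6$ of $\pm e$, and there its second derivative does not vanish. So it has exactly two critical points, a nondegenerate maximum $b_+$ in the arc around $e$ and a nondegenerate minimum $b_-$ in the arc around $-e$.

The next lemma is modelled on the rotating plane argument in von Neumann's proof of Rad\'o's lemma \cite{Neu31}.

\begin{Lem}\label{wind}
Let $R\subset\R^2$ be a compact convex domain. Let the functions $a_\theta\in C^0(R)$ and the points $z_\pm(\theta)\in R$ and $b_\pm(\theta)\in\partial R$ depend continuously on $\theta\in\K$. Assume that $z_\pm(\theta)$ can be joined to $b_\pm(\theta)$ by a path in $\{\pm a_\theta>0\}$. Then the loops $z_+-z_-$ and $b_+-b_-$ have the same winding number around $0$.
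\end{Lem}
\begin{proof}
Let $\alpha_\pm:[0,1]\to R$ be such paths and let $\Theta(\theta)$ be the total change of the argument of $\alpha_+(t)-\alpha_-(t)$. Since $\alpha_+(t)-\alpha_-(t')$ never vanishes, $\Theta$ is the sum of the changes of argument of $z_+-\alpha_-$ and of $\alpha_+-b_-$. As $\arg(z-b_-)$ has a continuous branch on $R\setminus\{b_-\}$, the number $\Theta$ does not depend on the choice of $\alpha_+$. By symmetry it does not depend on the choice of $\alpha_-$. For nearby $\theta$ one may use the same paths, prolonged by short segments. So $\Theta$ is a continuous branch of $\arg(b_+-b_-)-\arg(z_+-z_-)$.
\end{proof}

\section{Approximation of Lipschitz graphs}\label{sec3}
In this section $F:\Dc\to\R^n$ is a Lipschitz map whose graph $G(x):=(x,F(x))$ is saddle. Let $d(x,x')$ be the infimum of the lengths of $G\circ c$ over all paths $c$ in $\Dc$ from $x$ to $x'$. Then $d$ is a geodesic metric, bi-Lipschitz equivalent to the Euclidean one.

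\subsection{Polyhedral variant}
\begin{Lem}\label{scheme}
For every triangulation of $\Dc$ there is a uniform limit $y$ of convex combination maps on it, all equal to $G$ at the boundary vertices, with the following property. Let $\varphi:=G-y$, let $v_0,\dots,v_m$ be an edge path and $l:=\sum_i|G(v_{i+1})-G(v_i)|$. Then
\[
|y(v_m)-y(v_0)|\leq l\qquad\text{and}\qquad \varphi(v_0)\cdot(y(v_m)-y(v_0))\leq l^2.
\]
\end{Lem}
\begin{proof}
Fix a small $\tau>0$. Consider the maps $y$ from the vertex set to the convex hull of $G(\Dc)$ that equal $G$ at boundary vertices. For an interior vertex $v$ let $T(y)(v)$ be the point nearest to $G(v)$ in the convex set
\[
\Big\{\sum_{u\sim v}w_u\,y(u)\ :\ w_u\geq\tau,\ \sum_{u\sim v}w_u=1\Big\}.
\]
The map $T$ is continuous and so has a fixed point $y^\tau$ by Brouwer's theorem. This fixed point defines a convex combination map. Let $y$ be a subsequential limit as $\tau\to0$. Then $y(v)$ is the point nearest to $G(v)$ in the convex hull of $\{y(u):u\sim v\}$. Hence
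\begin{equation}\label{obtuse}
\varphi(v)\cdot(y(u)-y(v))\leq0\qquad\text{for }u\sim v.
\end{equation}
This also holds at boundary vertices, where $\varphi(v)=0$. Adding \eqref{obtuse} for both ends of an edge gives $(\varphi(u)-\varphi(v))\cdot(y(u)-y(v))\geq0$. So both $|y(u)-y(v)|$ and $|\varphi(u)-\varphi(v)|$ are at most $|G(u)-G(v)|$. This proves the first inequality. By \eqref{obtuse} also
\[
\varphi(v_0)\cdot(y(v_m)-y(v_0))\leq\sum_i(\varphi(v_0)-\varphi(v_i))\cdot(y(v_{i+1})-y(v_i))\leq l^2.\qedhere
\]
\end{proof}

The saddle property of $G$ enters through the next lemma. Its proof perturbs a maximum by linear functions, as in the maximum principles of Alexandrov and Jensen.

\begin{Lem}\label{rigid}
Let $y:\Dc\to\R^{2+n}$ equal $G$ on $\K$ and set $\varphi:=G-y$. Assume that for all $x,x'\in\Dc$
\[
|y(x')-y(x)|\leq d(x,x')\qquad\text{and}\qquad\varphi(x)\cdot(y(x')-y(x))\leq d(x,x')^2.
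\]
Then $y=G$.
\end{Lem}
\begin{proof}
Set $\psi:=\frac12|\varphi|^2$ and
\begin{align*}
E(x,x')&:=\psi(x')-\psi(x)-\varphi(x)\cdot(G(x')-G(x))\\
&\phantom{:}=\tfrac12|\varphi(x')-\varphi(x)|^2-\varphi(x)\cdot(y(x')-y(x)).
\end{align*}
The maps $y$ and $\varphi$ are Lipschitz. So the second assumption, applied to $(x,x')$ and to $(x',x)$, gives a constant $C$ with $|E(x,x')|\leq C|x-x'|^2$. Directly from the definition,
\begin{equation}\label{chain}
E(x_0,x_m)=\sum_{i=0}^{m-1}\Big(E(x_i,x_{i+1})+(\varphi(x_i)-\varphi(x_0))\cdot(G(x_{i+1})-G(x_i))\Big).
\end{equation}

Assume $\varphi\neq0$ and fix $0<\eta<\frac14\max\psi$. For $\xi\in\R^2$ set
\[
H(\xi):=\max_{x\in\Dc}\big(\psi(x)+\eta|x|^2+\xi\cdot x\big)
\]
and let $p(\xi)$ be a maximizer. Then $H$ is convex, $p(\xi)\in\partial H(\xi)$, and $p(\xi)\in\Do$ for $|\xi|<\eta$. By Alexandrov's theorem \cite[theorem~14.25]{Vil09}, at almost every $\xi$ the map $p$ is differentiable, its derivative is symmetric, and $H$ has a second order expansion with this Hessian. By Stepanov's theorem $G\circ p$ and $y\circ p$ are also differentiable almost everywhere. We claim that almost everywhere
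\begin{equation}\label{short}
|D(y\circ p)\zeta|\leq|D(G\circ p)\zeta|\qquad\text{for all }\zeta\in\R^2.
\end{equation}
By \cite[3.1.8]{Fed69} almost all of $\R^2$ is covered by countably many compact sets $Z$ on which $p$ is Lipschitz and at whose points all three maps are differentiable. For a line in direction $\zeta$, the restriction of $p$ to its intersection with $Z$ extends to a Lipschitz curve $c$ in $\Dc$. By the first assumption $|(y\circ c)'|\leq|(G\circ c)'|$ almost everywhere. At almost every point of the intersection these are the two sides of \eqref{short}. Fubini's theorem, applied to a countable dense set of directions, proves the claim.

Fix $\xi_0$ with $|\xi_0|<\eta$ at which all of this holds. Set $x_0:=p(\xi_0)$, $Q:=Dp(\xi_0)$ and
\[
\omega(x):=H(\xi_0)-\psi(x)-\eta|x|^2-\xi_0\cdot x\geq0.
\]
For $\ell:=\varphi(x_0)+(2\eta x_0+\xi_0,0)\in\R^2\times\R^n$ one has
\[
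\ell\cdot(G(x)-G(x_0))=-\omega(x)-E(x_0,x)-\eta|x-x_0|^2.
\]
By \eqref{max}, for every small $t>0$ the left side is nonnegative at some point $x(t)$ with $|x(t)-x_0|=t$. Hence
\begin{equation}\label{bad}
\omega(x(t))\leq Ct^2\qquad\text{and}\qquad E(x_0,x(t))\leq-\eta t^2.
\end{equation}
From now on let $t\to0$ along a sequence for which $(x(t)-x_0)/t$ converges to a unit vector $e$. For every $\chi\in\ker Q$,
\[
H(\xi_0)+t\chi\cdot x_0+o(t^2)=H(\xi_0+t\chi)\geq H(\xi_0)-\omega(x(t))+t\chi\cdot x(t),
\]
and so $\chi\cdot e\leq C$. Thus $e\perp\ker Q$, and $e=Q\zeta$ for some $\zeta$. Let $v$ and $w$ be the derivatives of $G\circ p$ and $\varphi\circ p$ at $\xi_0$ in direction $\zeta$. By \eqref{short} we have $|v-w|\leq|v|$, and hence $v\cdot w\geq0$.

Fix an integer $M>C/\eta$. Apply \eqref{chain} to the points $x_i:=p(\xi_0+\frac{it}{M}\zeta)$ for $0\leq i\leq M$ and $x_{M+1}:=x(t)=x_M+o(t)$. This gives
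\[
E(x_0,x(t))\geq-\frac{C}{M}\,t^2+\frac{M-1}{2M}\,(v\cdot w)\,t^2-o(t^2),
\]
which contradicts \eqref{bad}.
\end{proof}

As in \cite{PS19a} we use finite graphs that almost realize finitely many distances.

\begin{Prop}\label{poly}
$G$ is a uniform limit of convex combination maps $y_k$ that equal $G$ at the boundary vertices and whose interior vertices become dense in $\Dc$.
\end{Prop}
\begin{proof}
Lengths and $\Ha$ refer to $d$. Call a finite embedded graph $\Lambda\subset\Dc$ admissible if it contains $\K$, has finite length, and its faces are Jordan domains. Let $v\neq v'$ be points of such a graph and $\eps>0$. We claim that $\Lambda$ lies in an admissible graph in which $v$ and $v'$ are joined by a path of length at most $d(v,v')+\eps$.

Let $c$ be a geodesic from $v$ to $v'$. Choose a compact neighbourhood $U$ of $c\cap\Lambda$ in $\Lambda$ that is a finite union of arcs and satisfies $\Ha(U\setminus c)<\eps$. Starting at $v$, follow an arc in the current component of $U$ to the last point of $c$ in this component. Then follow $c$ until it meets $\Lambda$ again, necessarily in a new component, and repeat. After finitely many steps we reach $v'$, along a path of length at most $\Ha(c\cup U)$. The parts of this path outside $\Lambda$ are finitely many disjoint cross-cuts of faces. This proves the claim.

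For $k\geq2$ take the polar grid with radii $i2^{-k}$ and angles $2\pi j2^{-k}$, and let $V_k$ be its vertex set. Apply the claim with $\eps=\frac1k$ to all pairs in $V_k$. Subdivide the edges of the resulting graph and, using Schoenflies' theorem, cone off each face from a new vertex. This gives a triangulation. Let $y_k$ be the map provided by lemma~\ref{scheme}.

On $V_k$ the map $y_k$ satisfies the inequalities of lemma~\ref{rigid} with $d+\frac1k$ in place of $d$. A subsequence therefore converges on $\bigcup V_k$, and the limit extends to a map satisfying the assumptions of that lemma. So the limit is $G$. By the first inequality it follows that $\max_{V_k}|y_k-G|\to0$. The boundary of each cell of the polar grid is mapped by $y_k$ to a curve of length $O(2^{-k})$. By \eqref{max} the image of the cell has diameter $O(2^{-k})$. Hence $y_k\to G$ uniformly. Finally replace each $y_k$ by a sufficiently close convex combination map.
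\end{proof}

\subsection{Smooth variant}
We use the familiar device of modelling a network by a medium that conducts only along a thickened graph.

\begin{Lem}\label{ribbon}
Let $\Gamma:\K\to\R^N$ be smooth, $y$ a convex combination map equal to $\Gamma$ at the boundary vertices, and $\eps>0$. Then there is a smooth field $\sigma$ of $2\times2$ matrices on $\Dc$, with positive definite symmetric part, such that the image of the solution $Y$ of
\[
\operatorname{div}(\sigma\nabla Y)=0,\qquad Y_{|\K}=\Gamma,
\]
passes within $\eps$ of $y(v)$ for every interior vertex $v$.
\end{Lem}
\begin{proof}
Discard the edges joining two boundary vertices. For an interior vertex $u$ let $n_u$ be its number of boundary neighbours. The matrix $(w_{vu})$ indexed by interior vertices has spectral radius less than $1$. So the system $\pi_u=n_u+\sum_v\pi_vw_{vu}$ is solved by a geometric series, and all $\pi_u$ are positive. Set $q_{vu}:=\pi_vw_{vu}$ if $v$ is interior, $q_{vu}:=1$ otherwise, and $j_{vu}:=q_{vu}-q_{uv}$. At each interior vertex $v$,
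\begin{equation}\label{balance}
\sum_{u\sim v}j_{vu}=0\qquad\text{and}\qquad\sum_{u\sim v}q_{vu}(y(u)-y(v))=0.
\end{equation}
For an edge $vu$ write $j=j_{vu}$ and set $c:=j/\log(q_{vu}/q_{uv})>0$, or $c:=q_{vu}$ if $j=0$. Define $\tau$ by $\tau(0)=0$ and $c\tau'(t)=q_{vu}e^{-jt/c}$. Then
\[
c\tau''+j\tau'=0,\qquad\tau(1)=1,\qquad c\tau'(0)=q_{vu},\qquad c\tau'(1)=q_{uv}.
\]

Redraw the graph smoothly, keeping the boundary vertices fixed, and thicken it. Interior vertices become disjoint discs $B_v\subset\Do$ with union $B$. Edges become disjoint bands with positively oriented coordinates $(t,r)\in[0,1]^2$, where $t$ runs from $v$ to $u$. Bands leading to a boundary vertex end on short arcs of $\K$ near that vertex. Let $Y_0$ equal $y(v)$ on $B_v$ and $y(v)+\tau(t)(y(u)-y(v))$ on the bands. If the arcs are close enough to their vertices, $Y_0$ extends to a Lipschitz map on $\Dc$ with $|Y_0-\Gamma|<\frac\eps2$ on $\K$. By the first equation in \eqref{balance} there is a Lipschitz function $h$ on $\Dc$ that is locally constant outside the discs and bands and satisfies $dh=j\,dr$ on each band.

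For $\lambda>0$ consider the bilinear form
\[
\mathcal E(f,g):=\sum_{\text{bands}}\int c\,f_tg_t\,dt\,dr+\int_{\Do}h\,df\wedge dg+\lambda\int_B\nabla f\cdot\nabla g+\frac1\lambda\int_{\Do}\nabla f\cdot\nabla g.
\]
It equals $\int\sigma\nabla f\cdot\nabla g$ for a bounded measurable $\sigma$ with uniformly positive symmetric part. Let $g\in W^{1,2}_0(\Do)$. Integrating by parts, componentwise in $Y_0$, we see that the first two terms of $\mathcal E(Y_0,g)$ add up to
\[
\sum_{\text{bands}}\int(Y_0)_t\,(c\,g_t-j\,g)\,dt\,dr=-\sum_{v\text{ interior}}\ \sum_{u\sim v}q_{vu}(y(u)-y(v))\,g_{vu}.
\]
Here $g_{vu}$ is the mean of $g$ over the end of the band $vu$ at $B_v$. By \eqref{balance} we may subtract from $g_{vu}$ the mean of $g$ over $B_v$. The trace and Poincar\'e inequalities then bound the sum by a multiple of $\|\nabla g\|_{L^2(B)}$. The third term of $\mathcal E(Y_0,g)$ vanishes. Therefore
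\[
|\mathcal E(Y_0,g)|\leq C\lambda^{-1/2}\,\mathcal E(g,g)^{1/2}
\]
with $C$ independent of $\lambda$.

Let $Y_\lambda$ be the weak solution of $\operatorname{div}(\sigma\nabla Y_\lambda)=0$ with the boundary values of $Y_0$, given by the Lax--Milgram theorem. Each component $g$ of $Y_\lambda-Y_0$ satisfies $\mathcal E(g,g)\leq C^2/\lambda$. So as $\lambda\to\infty$ we have $g_t\to0$ in $L^2$ on the bands and $\nabla g\to0$ in $L^2(B)$. Following edge paths from the boundary we obtain $Y_\lambda\to y(v)$ in $L^2(B_v)$ for every $v$.

Fix a large $\lambda$ and mollify $\sigma$. The corresponding solutions converge in $W^{1,2}$ to $Y_\lambda$. So for some smooth $\sigma$ the solution comes within $\frac\eps2$ of each $y(v)$. By the maximum principle, replacing its boundary values by $\Gamma$ changes it by less than $\frac\eps2$.
\end{proof}

\begin{Prop}\label{smooth}
Assume that $\gamma:=F_{|\K}$ is smooth. Then $F$ is a uniform limit of smooth maps $F_k$ solving equations as in theorem~\ref{thm3}.
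\end{Prop}
\begin{proof}
Apply lemma~\ref{ribbon} with $\Gamma(b)=(b,\gamma(b))$ and $\eps=\frac1k$ to the map $y_k$ of proposition~\ref{poly}. The solution $Y=(X,f)$ is smooth on $\Dc$. We use the classical argument of Rad\'o and Kneser. For $e\in\K$ and $|\zeta|\leq\kappa(\gamma)$ the function $a:=e\cdot X+\zeta\cdot f$ solves the equation and has the boundary values \eqref{uni}. It has no critical point on $\K$, by Hopf's lemma at $b_\pm$. Around an interior critical point $z$ the function $a-a(z)$ would change sign at least four times, see \cite{HW53}. By the maximum principle it would then change sign at least four times on $\K$, which is impossible. So $a$ has no critical points.

Taking $\zeta=0$ shows that $X$ is a local diffeomorphism. It maps $\Do$ into $\Do$ and is the identity on $\K$, so it is a diffeomorphism of $\Dc$. Set $F_k:=f\circ X^{-1}$. Then $e+(DF_k)^T\zeta\neq0$ for all $e$ and $\zeta$ as above, and hence $F_k$ is $\frac1\kappa$-Lipschitz. In the coordinates $X$ the elliptic operator annihilates affine functions, so it has no lower order terms.

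The graph of $F_k$ passes within $\frac1k+\max|y_k-G|$ of $G(v)$ for every interior vertex $v$. These vertices become dense and the $F_k$ are uniformly Lipschitz. Therefore $F_k\to F$ uniformly.
\end{proof}

\section{Approximation of singular discs}\label{sec4}
\subsection{Lifting}
\begin{Lem}\label{lift}
Let $s:\Dc\to\R^n$ be a saddle disc, $\Gamma:\K\to\R^m$ continuous and $\delta>0$. Then $\Gamma$ has a continuous extension $v:\Dc\to\R^m$ such that $(s,v)$ is $\delta$-saddle.
\end{Lem}
\begin{proof}
We show by induction on $m$ that for every finite set $\mathcal A$ of affine functions on $\R^{n+m}$ there is an extension $v$ such that no $A(s,v)$ with $A\in\mathcal A$ has a cap. For $m=0$ this is the assumption.

Let $m\geq 1$ and let $t$ be the last coordinate. The functions in $\mathcal A$ that depend on $t$ are nonzero multiples of functions $t-A_i$ with $A_i$ independent of $t$. Apply the inductive hypothesis to the remaining functions in $\mathcal A$ and to all differences $A_i-A_j$. This gives the first $m-1$ coordinates $v'$ of $v$. Set $a_i:=A_i(s,v')$, so that no $a_i-a_j$ has a cap. Let $f_0$ be any continuous extension of the last coordinate of $\Gamma$. We need an extension $f$ such that no $f-a_i$ and no $a_i-f$ has a cap.

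We use Perron's method. Let $\mathcal S$ be the set of continuous functions $f$ with $f=f_0$ on $\K$ and $f(z)\in\{f_0(z),a_1(z),a_2(z),\dots\}$ for all $z$. On a segment the oscillation of such an $f$ is at most the sum of the oscillations of $f_0$ and the $a_i$. So $\mathcal S$ is compact in $C^0(\Dc)$. If $U$ is a cap of $f-a_i$ or of $a_i-f$, then replacing $f$ by $a_i$ on $U$ gives another element of $\mathcal S$.

Let $\mathcal S'$ be the set of $f\in\mathcal S$ for which no $f-a_i$ has a cap. It contains every minimizer of $\int f$ over $\mathcal S$. It also contains the supremum $f$ of any chain $(f_\alpha)$ in $\mathcal S'$, because each component of $\{f>a_i\}$ contains a component of some $\{f_\alpha>a_i\}$. So $\mathcal S'$ has a maximal element $f$.

Suppose that $a_i-f$ has a cap $U$, and let $f'\geq f$ be obtained by the replacement on $U$. By maximality some $f'-a_j$ has a cap $V$. If $V$ contained a point outside $U$, it would contain the component of $\{f>a_j\}$ through this point and hence meet $\K$. So $V\subset U$. But then $f'=a_i$ on $\bar V$, and $V$ is a cap of $a_i-a_j$. This contradiction completes the induction.

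Now let $\mathcal A$ contain the functions $\pm t_i-\max|\Gamma|$, where $t_1,\dots,t_m$ are the coordinates of $\R^m$. Then $|(s,v)|\leq\rho$ for some $\rho>0$ independent of the rest of $\mathcal A$. Let $\mathcal A$ also contain all functions $w\mapsto\ell\cdot w-c$, where $\ell$ lies in a finite $\frac{\delta}{8\rho}$-net of the unit sphere, $c\in\frac\delta2\mathbb Z$ and $|c|\leq\rho+\delta$. Then $(s,v)$ is $\delta$-saddle.
\end{proof}

\subsection{Regularity of the lifts}
The first lemma is a coarse parametric form of Rad\'o's lemma.

\begin{Lem}\label{rado}
Let $\gamma:\K\to\R^n$ be smooth and let $(x,f):\Dc\to\R^2\times\R^n$ be $\delta$-saddle with boundary values $(b,\gamma(b))$. Then for all $z_+,z_-\in\Dc$
\[
\kappa(\gamma)\,|f(z_+)-f(z_-)|\leq|x(z_+)-x(z_-)|+4\delta.
\]
\end{Lem}
\begin{proof}
Suppose not, and let $\zeta$ be the vector of length $\kappa(\gamma)$ in direction $f(z_+)-f(z_-)$. For $e\in\K$ let $a_e$ be the function $e\cdot x+\zeta\cdot f$ minus the mean of its values at $z_+$ and $z_-$. Then $\pm a_e(z_\pm)>2\delta$. As $|(e,\zeta)|\leq2$, the point $z_\pm$ is joined to $\K$ within $\{\pm a_e>0\}$. Continue along $\K$ to the critical point $b_\pm(e)$ of \eqref{uni}. The loop $b_+-b_-$ has winding number $1$ while $z_+-z_-$ is constant. This contradicts lemma~\ref{wind}.
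\end{proof}

The next two lemmas are a coarse version of the monotonicity theorem of Petrunin and Stadler \cite{PS19b}.

\begin{Lem}\label{conn}
Let $x:\Dc\to\R^2$ be $\delta$-saddle and the identity on $\K$. Let $p\in\Dc$ and $r>0$. Then any two points $z_0,z_1\in x^{-1}(B(p,r))$ are joined by a path in $x^{-1}(B(p,r+3\delta))$.
\end{Lem}
\begin{proof}
Extend $x$ to $\R^2$ by the identity. Suppose that $z_0$ and $z_1$ lie in different components of the compact set $x^{-1}(\bar B(p,r+2\delta))$. Then they are separated by a Jordan curve $c$ in its complement. Let $e(\theta)$ be the unit vector in direction $x(c(\theta))-p$ and set
\[
a_\theta:=e(\theta)\cdot(x-p)-r-\delta.
\]
Then $a_\theta(c(\theta))>\delta$ and $a_\theta(z_i)<-\delta$. Let $R=\bar B(0,\rho)$ be a large disc. For each $e\in\K$, every $z\in R$ is joined to $\rho e$ by a path in $R$ along which $e\cdot x>e\cdot x(z)-\delta$. Namely first leave $\Do$, then follow a circle around $0$, and then a radius. So lemma~\ref{wind} applies with $z_+=c$, $z_-=z_i$ and $b_\pm=\pm\rho e$. It shows that $c$ has the same winding number around $z_0$ and $z_1$, a contradiction.

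Hence $z_0$ and $z_1$ are joined by a path in the open set $x^{-1}(B(p,r+3\delta))\subset\R^2$. Its nearest point projection to $\Dc$ stays in this set.
\end{proof}

\begin{Lem}\label{homeo}
Let $x_k:\Dc\to\R^2$ be $\frac1k$-saddle and the identity on $\K$. Then there are homeomorphisms $g_k$ of $\Dc$ such that $x_k\circ g_k\to\mathrm{id}$ uniformly.
\end{Lem}
\begin{proof}
Compose $x_k$ with the nearest point projection to $\Dc$, which changes it by at most $\frac1k$. Identify $\Dc$ with $P=[0,1]^2$ by a fixed homeomorphism. We obtain a map $x=(x^1,x^2):P\to P$ that is the identity on $\partial P$ and hence onto. Fix $N$ and set $\eta:=\frac1{10N}$. For large $k$ the following holds.
\begin{itemize}
\item[$(*)$] Every $z\in P$ is joined to every $b\in\partial P$ by a path whose image under $x$ is uniformly $\eta$-close to the linearly parametrized segment from $x(z)$ to $b$.
\end{itemize}
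To see this, subdivide the segment finely, choose preimages of the division points, and join consecutive ones by lemma~\ref{conn}.

For $0<i<N$ apply $(*)$ to $(\frac iN,0)$ and $(\frac iN,1)$. Perturb the path to be polygonal and interior except at its ends, and erase its loops. This gives a cross-cut $\alpha_i$ along which $|x^1-\frac iN|<\eta$ and $x^2$ never drops by more than $2\eta$. Let $\alpha_0$ and $\alpha_N$ be the vertical sides of $P$. The $\alpha_i$ are disjoint and cut $P$ into $N$ strips. On the $i$-th strip $x^1$ lies within $2\eta$ of $[\frac{i-1}N,\frac iN]$. Otherwise $(*)$, applied to a horizontal segment, would give a path from this strip to a vertical side that avoids $\alpha_{i-1}$ and $\alpha_i$.

For $0<j<N$ the set $\{x^2=\frac jN\}$ separates the bottom of each strip from its top. So $\{|x^2-\frac jN|<\eta\}$ contains a cross-cut of the $i$-th strip from $\alpha_{i-1}$ to $\alpha_i$. These cross-cuts are disjoint, and they occur in the order of $j$ since $x^2$ is almost monotone along the $\alpha_i$. They cut the strips into cells $C_{ij}$. On $\partial C_{ij}$ the function $x^2$ lies within $3\eta$ of $[\frac{j-1}N,\frac jN]$. By $(*)$, applied to vertical segments, it lies within $4\eta$ of this interval on all of $C_{ij}$.

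Now take the standard $N\times N$ grid in $P$. Move the ends of its interior horizontal edges vertically by less than $\eta$, so that they occur in the same order as the ends of the cross-cuts on the $\alpha_i$. By Schoenflies' theorem there is a homeomorphism $g$ of $P$ that maps the resulting cells onto the $C_{ij}$. Then $|x\circ g-\mathrm{id}|\leq\frac3N$. As $N$ was arbitrary, the lemma follows.
\end{proof}

\subsection{Projection}
\begin{Prop}\label{resolve}
Let $s:\Dc\to\R^n$ be a saddle disc and $\eps>0$. Then there are a homeomorphism $g$ of $\Dc$ and a Lipschitz map $F:\Dc\to\R^n$, with smooth boundary values and saddle graph, such that $|s\circ g-F|<\eps$. If the graph of $s$ is saddle, one may take $g=\mathrm{id}$.
\end{Prop}
\begin{proof}
Choose a smooth curve $\gamma$ with $|\gamma-s|<\frac\eps2$ on $\K$. By lemma~\ref{lift} the curve $\Gamma(b)=(b,\gamma(b))$ has extensions $(x_k,f_k)$ such that $(s,x_k,f_k)$ is $\frac1k$-saddle. Testing with the functions $\ell\cdot(s-f_k)$ gives $|s-f_k|\leq\frac\eps2+\frac2k$.

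Let $g_k$ be given by lemma~\ref{homeo}. The maps $f_k\circ g_k$ are uniformly bounded. By lemma~\ref{rado} they are $\frac1{\kappa(\gamma)}$-Lipschitz up to additive errors tending to $0$. So a subsequence converges uniformly to a Lipschitz map $F$. Its graph is a uniform limit of the $\frac1k$-saddle maps $(x_k,f_k)\circ g_k$. Hence it is saddle and contains $\Gamma(\K)$, so that $F_{|\K}=\gamma$. Take $g=g_k$ for a large $k$.

If the graph of $s$ is saddle, apply lemma~\ref{lift} to $(\mathrm{id},s)$ instead of $s$. Since $x_k-\mathrm{id}$ vanishes on $\K$, we then get $|x_k-\mathrm{id}|\leq\frac2k$ and may take $g_k=\mathrm{id}$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm1}]
Let $F$ and $g$ be as in proposition~\ref{resolve}. Project the maps $y_k$ of proposition~\ref{poly} to $\R^n$ and precompose with $g^{-1}$. This proves (1).

For (2) let $F_k$ be as in proposition~\ref{smooth}. For every linear map $M:\R^2\to\R^n$ the map $F_k+M$ solves the same equation as $F_k$. So it is saddle by the maximum principle. The $n\times2$ matrices of rank $1$ and of rank $0$ form manifolds of codimension $n-1$ and $2n$. For almost every $M$ the map $DF_k+M$ and its restriction to $\K$ are transverse to both. Then $F_k+M$ is an immersion if $n\geq4$, and has finitely many singular points if $n=3$. Choose $M$ small and precompose with a diffeomorphism of $\Dc$ uniformly close to $g^{-1}$.
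\end{proof}

\begin{proof}[Proof of theorem~\ref{thm3}]
If the graph of $u$ is saddle, combine propositions~\ref{resolve} and~\ref{smooth}. Conversely, the graphs of the $u_k$ satisfy \eqref{max} by the maximum principle, and so does their limit.
\end{proof}

\section{The obstruction in dimension three}\label{sec5}
\begin{Prop}\label{tangent}
Let $s_k:\Dc\to\R^3$ be smooth immersed saddle discs converging uniformly to $s$. Assume that near $z_0\in\Do$ the map $s$ is smooth and maps no arc into a line. Let $z_k\to z_0$ and $\ell_k\to\ell\in\R^3$. If $z_0$ is not a critical point of $\ell\cdot s$, then for large $k$ the point $z_k$ is not a critical point of $\ell_k\cdot s_k$.
\end{Prop}
\begin{proof}
After rescaling $\ell$ and the $\ell_k$ we may choose coordinates $(t,h)\in R=[-1,1]^2$ centred at $z_0$ such that $h=\ell\cdot(s-s(z_0))$. We claim the following for large $k$ and for every function $f=A\circ s_k$, with $A$ affine, that is sufficiently close to $h$ on $R$. Each point $z\in R$ with $|t|<\frac12$ and $\pm f(z)>0$ is joined to $(0,\pm1)$ within $R\cap\{\pm f>0\}$.

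Set $R':=[\frac12,1]\times[-1,1]$. The arc $s([\frac12,1]\times\{0\})$ does not lie in a line. So there is an affine function $m$ such that $m\circ s$ equals $-1$ at $(\frac12,0)$ and $(1,0)$, and equals $1$ at some $(t_0,0)$ in between. Choose first $\lambda$ large and then $h_0>0$ small such that
\[
m\circ s\pm\lambda h<0\ \text{ on }\partial R'\cap\{\pm h\leq h_0\},\qquad m\circ s>0\ \text{ on }\{t_0\}\times[-h_0,h_0].
\]
Make the same choices on the left of $R$, with a common $h_0$. We may assume that these inequalities persist for $s_k$ and $f$ in place of $s$ and $h$, on the same sets, and that $|f-h|<h_0$. Set $a_\pm:=m\circ s_k\pm\lambda f$.

By symmetry it suffices to treat $f(z)>0$. Suppose that the component $W$ of $R\cap\{f>0\}$ containing $z$ misses $\{h\geq h_0\}$. Then $W\subset\{|h|<h_0\}$. As $s_k$ is saddle, $W$ meets a vertical side of $R$, say the right one. So $W$ contains an arc $\beta$ crossing $R'$ from left to right. Then $\mu:=\max_\beta m\circ s_k$ is positive, and $a_+>\mu$ at a point of $\beta$ where this maximum is attained. From there a path in $R'\cap\{a_+>\mu\}$ leads to $\partial R'$, and it must end in $\{h>h_0\}$. Since $W$ misses this set, the path contains a point $z'$ with $f(z')\leq0$ after its last visit to $\beta$. Then $a_-(z')\geq a_+(z')>\mu$. So a path in $R'\cap\{a_->\mu\}$ leads from $z'$ to $\partial R'$, and it must end in $\{h<-h_0\}$. This second path avoids $\beta$, because $a_-<\mu$ on $\beta$. We have joined the top of $R'$ to its bottom without meeting $\beta$, which is impossible. This proves the claim.

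Now assume that $z_k$ is a critical point of $\ell_k\cdot s_k$ for some large $k$. As $s_k$ is an immersion, there are vectors $n_e\in\R^3$, depending linearly on $e\in\R^2$, such that $n_e\cdot s_k$ has gradient $e$ at $z_k$ in our coordinates. For small $\eps>0$ the claim applies to all the functions
\[
f_e:=(\ell_k+\eps n_e)\cdot(s_k-s_k(z_k)),\qquad e\in\K.
\]
For small $r>0$ we have $\pm f_e(z_k\pm re)>0$ for all $e\in\K$. This contradicts lemma~\ref{wind} with $z_\pm=z_k\pm re$ and $b_\pm=(0,\pm1)$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm2}]
The map $s$ is harmonic and hence saddle. We check that it maps no arc into a line. Otherwise $\operatorname{Re}e^{z(t)}$ is affine in $t$ along a piece of a curve $z(t)=\sqrt{w_0+tw_1}$ with $w_1\neq0$. By analyticity this holds along a whole ray from $0$ or a whole branch of a rectangular hyperbola centred at $0$. It fails on the imaginary axis, since $\cos\sqrt t$ is not affine. In all other cases $|\operatorname{Re}z|$ grows like $\sqrt{|t|}$ along one end. If $\operatorname{Re}z\to-\infty$ there, the affine function is zero, although $\operatorname{Re}e^z>0$ on $\Dc$. If $\operatorname{Re}z\to+\infty$, then $\operatorname{Im}z$ tends to $0$ or $\pm\infty$, and $\operatorname{Re}e^{z(t)}$ is not $O(|t|)$.

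Suppose that smooth immersed saddle discs $s_k$ converge uniformly to $s$. Let $\Pi:\mathbb C\times\R\to\mathbb C$ be the projection and $\Omega:=\{\frac14\leq|z|\leq\frac34\}$. By proposition~\ref{tangent} and compactness, $\Pi\circ s_k$ is a local diffeomorphism on $\Omega$ for large $k$. There we can write $\Pi\circ s_k=w_k^2$ with $w_k\to\mathrm{id}$ uniformly. For large $k$ the map $w_k$ is an orientation preserving local diffeomorphism, and every point near the circle $\{|z|=\frac12\}$ has degree $1$ and so exactly one preimage. Hence $w_k$ maps a smooth Jordan curve $c$ diffeomorphically onto this circle, preserving the winding number around $0$. Both curves have turning number $1$, so the loop $Dw_k\circ c$ is contractible in $GL_2(\R)$. Therefore the gradient of $e_1\cdot s_k=\operatorname{Re}(w_k^2)$, which is $2(Dw_k)^T\bar w_k$, has winding number $-1$ along $c$.

Let $\nu$ be the unit normal of $s_k$ on the disc bounded by $c$. Along $c$ it is never horizontal, so $\nu(c)$ lies in the open upper or lower hemisphere. Choose $e\in S^2$ close to $e_1$ such that $e$ and $-e$ are regular values of $\nu$. The critical points of $e\cdot s_k$ are the points where $\nu=\pm e$. The index of each is the sign of the Gauss curvature, that is, of the Jacobian of $\nu$. So the winding number above equals $\deg(\nu,e)+\deg(\nu,-e)$. As $e$ and $-e$ lie in the same component of $S^2\setminus\nu(c)$, this number is even, a contradiction.
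\end{proof}

\end{document}
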